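\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\eop}{\ $\Box$\medskip}

\begin{document}
\title{On the smallest non-symplectic representations of the mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $g\geq 6$ every projective representation of the mapping class group $\M_g$ of dimension less than $2^g$ lifts to a linear one, whose composition factors are algebraic representations of $Sp(2g)$. The bound is sharp, since it is attained by the first non-trivial $SU(2)$-TQFT. In particular $\M_g$ has no faithful representation of dimension less than $2^g$, and the quotient groups $\M_g/N(t^r)$ have no non-trivial complex representation in these dimensions.
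\end{abstract}

\section{Introduction}

A TQFT in dimension 3 provides a projective representation of the mapping class group $\M_g$ of the closed oriented surface of genus $g$. Funar \cite{F1} proved that in the $SU(2)$ theory these representations have infinite image for $g\geq 2$, apart from a few levels. Dehn twists act in them with finite order. They are therefore very different from the algebraic representations of the symplectic group, on which $\M_g$ acts through homology. They are also large, their dimension being exponential in $g$. The purpose of this paper is to show that this size is unavoidable, and to find the exact dimension in which a new irreducible projective representation first appears.

Several results pointed in this direction. In \cite{F2} Funar used his theorem to bound from above the least dimension of a unitary representation with infinite image, and he gave a lower bound of order $\sqrt g$. Franks and Handel \cite{FH} and Korkmaz \cite{Ko} showed that for $g\geq3$ complex representations of dimension less than $2g$ are trivial. Korkmaz also treated dimension $2g$ and excluded faithful representations up to dimension $3g-3$. The classification was carried to dimension $2g+1$ by Kasahara \cite{Ka}, and to $3g-3$ by Kaufmann, Salter, Zhang and Zhong \cite{KSZZ}. The widest range known to us is that of Brevidelli \cite{Br}, who studies the kernels of representations of dimension at most $g(g-1)$.

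Let $\M_{g,1}$ be the mapping class group of the surface with one boundary circle. Our main result is the following.

\begin{theorem}\label{main}
Let $g\geq 6$, let $\M$ be $\M_g$ or $\M_{g,1}$, and let $k$ be an algebraically closed field. Every homomorphism $\rho:\M\to PGL_N(k)$ with $N<2^g$ lifts to a unique linear representation. In this representation the Torelli group and the non-separating Dehn twists act unipotently. Each composition factor is obtained from a rational representation of $Sp(2g,k)$ through the action of $\M$ on homology.
\end{theorem}

The bound cannot be improved. The $SU(2)$-TQFT of \cite{BHMV} at $r=3$ has two colors and its space in genus $g$ has dimension $2^g$. A non-separating twist acts on it with projective order 4, so no lift of this twist is unipotent. Some restriction on the genus is also needed, because $Sp(6,\mathbb{F}_2)$ has an irreducible complex representation of dimension 7.

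The works \cite{FH,Ko} proceed by studying the eigenspaces of one Dehn twist. We use many disjoint twists at once. A tensor product argument shows that in dimension less than $2^g$ the product of the operators $T_\gamma-1$ over $\lceil g/2\rceil$ disjoint curves with connected complement vanishes. A longest non-vanishing product then yields a vector which depends on a system of disjoint curves, additively in each curve. We call such a function a symbol. The heart of the proof is that a symbol with as few curves as possible depends only on their homology classes. Indeed each of the possible failures, involving one, two or three curves, either cancels or is itself a symbol with fewer curves.

Our notion of degree is modelled on the cross-effects of Eilenberg and Mac Lane \cite{EM}. Symbols imitate the tori $\gamma_1\times\cdots\times\gamma_j$ in configuration spaces of the surface, on whose homology the Torelli group is known to act unipotently \cite{Mo,BMW}. The use of the unit tangent bundle goes back to Johnson \cite{Jo} and Trapp \cite{Tr}.

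The first consequence concerns the linearity problem.

\begin{corollary}
For $g\geq 6$ the groups $\M_g$ and $\M_{g,1}$ have no faithful linear or projective representation of dimension $N<2^g$, over any field. The kernel always contains the $N$-th term of the lower central series of the Torelli group.
\end{corollary}
\pf A unipotent subgroup of $GL_N$ is nilpotent of class less than $N$, while the Torelli group contains a non-abelian free group.\eop

The second concerns the quotients $\M_g/N(t^r)$ by the normal closure of the $r$-th power of a non-separating twist $t$. They are infinite for $g\geq3$ and $r\neq 1,2,3,4,6,8,12$ by \cite{F1}.

\begin{corollary}
Let $g\geq 6$ and $r\geq1$. The group $\M_g/N(t^r)$ has no non-trivial complex projective representation of dimension less than $2^g$, and this bound is attained when $4$ divides $r$. The least dimension of a non-trivial projective unitary representation of $\M_g$ is exactly $2^g$. The least dimension of one with infinite image lies between
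\[ 2^g\qquad\mbox{and}\qquad \Big(\frac{5+\sqrt5}{2}\Big)^{g-1}+\Big(\frac{5-\sqrt5}{2}\Big)^{g-1}. \]
\end{corollary}
\pf Below dimension $2^g$ the twist $t$ has a unipotent lift. If the image of $t$ has finite order or is projectively unitary, this lift is the identity. Since $t$ normally generates $\M_g$, the representation is trivial. The upper bounds come from the unitary $SU(2)$ theory at $r=3$ and $SO(3)$ theory at $r=5$. The latter has infinite image by \cite{F1}.\eop

Whether $\M_g$ is linear is not decided here. We also do not know the best bound for linear, rather than projective, complex representations. It lies between $2^g$ and the dimension $(3^g-1)/2$ of the Weil representation of $Sp(2g,\mathbb{F}_3)$.

\section{Preliminaries}

\subsection{Curves and mapping class groups}

Surfaces are compact, connected and oriented. Curves are simple, closed, oriented and taken up to isotopy. We write $\M(R)$ for the mapping class group of $R$ relative to its boundary, and $\widehat R$ for the closed surface obtained by capping $R$ with disks. A {\em handle} is a subsurface of genus one with one boundary circle.

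A {\em $j$-system} in $R$ is an ordered tuple $c=(\gamma_1,\dots,\gamma_j)$ of disjoint curves with connected complement. We denote by $R_c$ the cut surface. The group $\M(R)$ is transitive on $j$-systems, and the stabilizer $\Stab(c)$ is the image of $\M(R_c)$.

Throughout, $\Sigma$ has genus $g$ and one boundary circle, and $H=H_1(\Sigma;\Z)$ carries the intersection form $x\cdot y$. The Torelli group is $\I(\Sigma)$. For a system $c$ in $\Sigma$ we write $c^\perp$ for the subgroup of $H$ orthogonal to its curves. It is the image of $H_1(\Sigma_c)$.

We shall use the following known facts. In the first three, $R$ has genus $h\geq2$ and $b\geq1$ boundary circles.

\begin{description}
\item[(M1)] $\M(R)$ is generated by the twists along $2h+b$ non-separating curves, any two of which meet at most once. They are a chain $c_1,\dots,c_{2h}$, a curve meeting only $c_4$, and $b-1$ curves meeting only $c_2$ (\cite[\S 2]{LP}, \cite[\S4.4]{FM}). The group is perfect if $h\geq 3$ \cite[\S5.1]{FM}.

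\item[(M2)] If $h\geq3$, the stabilizers of the two curves of a 2-system generate $\M(R)$. This is because each curve of (M1) misses $c_1$ or $c_{2h}$.

\item[(M3)] Let $P\subset R$ be cut off by one curve, have genus $p$ with $1\le p\leq h-2$, and contain at most one boundary circle of $R$. Let $P'\subset R$ be obtained from $P$ by adding one or more handles. Then $\M(R\setminus P)$ and $\M(P')$ generate $\M(R)$. To see this, take for $P$ a neighborhood of the last $2p$ curves of the chain, joined if necessary to the boundary circle which they face. The only curve of (M1) that crosses $\partial P$ is $c_{2h-2p}$, and it can be taken inside $P'$.

\item[(M4)] For $g\geq3$, $\M(\Sigma)$ has a presentation on the generators of (M1), with the commutation and braid relations and two further relations. These two involve only twists along non-separating curves of a fixed subsurface of genus 3 with one boundary circle (Wajnryb \cite{Wa}, see \cite[Theorem 5.3]{FM}). Such a subsurface contains a lantern whose seven curves are non-separating in it.

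\item[(M5)] On a closed surface of genus at least 3, two homologous non-separating curves are joined by a sequence of homologous curves in which consecutive ones are disjoint (Putman \cite{P1}, see also \cite{HM}).

\item[(M6)] Let $h_1,\dots,h_g$ be disjoint handles in $\Sigma$, with $g\geq3$. Then $\I(\Sigma)$ is generated by subgroups $\I(S)$, where $S$ is a subsurface of genus 3 with one boundary circle which contains three of the $h_i$ and misses the others (\cite{P2}, and \cite{CP} for the case with boundary).
\end{description}

We need (M5) for a surface $R$ with boundary. Call two disjoint non-separating curves of $R$ {\em adjacent} if they are homologous in $\widehat R$ and cut $R$ into two pieces, which either both have positive genus, or one of which is a pair of pants containing a boundary circle of $R$. In the last case we speak of a {\em slide}. A generic isotopy in $\widehat R$ amounts to a finite sequence of slides. So, if the genus is at least 3, non-separating curves of $R$ which are homologous in $\widehat R$ are joined by a sequence of adjacent curves.

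\subsection{The unit tangent bundle}

Let $R$ have genus $h\geq2$ and $b\geq1$ boundary circles, and let $UR$ be its unit tangent bundle. The group $H_1(UR)$ is free of rank $2h+b$. A curve $\gamma$ has a tangent lift $\vec\gamma\in H_1(UR)$. Let $\zeta$ be the class of the fiber, with the sign for which the lifts of the three boundary circles of a pair of pants add up to $\zeta$. The lifts of non-separating curves generate $H_1(UR)$. Indeed their images generate $H_1(R)$, and $R$ contains a pair of pants with non-separating boundary circles.

If $a$ and $b$ cross once, let $a\#b$ be the curve obtained by smoothing the crossing according to the orientations. Its lift is $\vec a+\vec b$.

\begin{lemma}\label{linear}
Let $u$ be an equivariant map from the non-separating curves of $R$ to an $\M(R)$-module $W$. Suppose that $u(a\#b)=u(a)+u(b)$ whenever $a$ and $b$ cross once. Then there is a unique homomorphism $\ell:H_1(UR)\to W$ with $\ell(\vec\gamma)=u(\gamma)$ for all non-separating $\gamma$.
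\end{lemma}
\pf Let $\bar b$ be $b$ with the opposite orientation. From $(a\#b)\#\bar b=a$ we get $u(\bar b)=-u(b)$. The curves $T_b^{\pm1}(a)$ are $a\#b$ and $a\#\bar b$. Hence, if $a$ and $b$ meet at most once,
\[ T_b^{\pm1}u(a)=u(a)\pm\varepsilon\, u(b),\qquad T_b^{\pm1}\vec a=\vec a\pm\varepsilon\,\vec b, \]
with the same $\varepsilon\in\{0,1,-1\}$ in both formulas.

The span of the lifts of the curves of (M1) is therefore invariant under $\M(R)$. It contains every non-separating lift, so it is all of $H_1(UR)$. There are $2h+b$ such curves, so their lifts form a basis. Define $\ell$ on this basis. The formulas show that $\ell$ is equivariant, and $\M(R)$ is transitive on non-separating curves.\eop

\subsection{The braid group on six strands}

Let $s_1,\dots,s_5$ be the generators of $B_6$, and let $J$ be the two-sided ideal of $k[B_6]$ generated by $s_1-s_2$. The second assertion below is contained, over $\C$, in the work of Formanek \cite{Fo}. We include an argument valid in every characteristic.

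\begin{lemma}\label{braid}
We have $J^2=J$. A module $W$ with $JW\neq0$ has dimension at least $4$.
\end{lemma}
\pf The commutator subgroup of $B_6$ is perfect \cite{GL}. Modulo $J^2$ it maps into the abelian group $1+J/J^2$, so it maps trivially. Hence $s_1-s_2\in J^2$.

Suppose that $JW\neq0$ and $\dim W\leq3$. Consecutive generators do not commute on $W$, since otherwise they would all be equal. So $s_1$ is not scalar, and its centralizer, which contains $s_3$ and $s_4$, is not commutative. This forces $s_1-\lambda$ to have rank one for some $\lambda\in k$. By conjugacy $s_i-\lambda=u_i\otimes f_i$ for all $i$, with $u_i\in W$ and $f_i\in W^*$.

If $|i-j|\geq2$ these two operators commute. They are not proportional, because some generator commutes with exactly one of them. Hence $f_i(u_j)=0$. The operators $s_i$ and $s_{i+1}$ do not commute and are exchanged by a conjugation, so $f_i(u_{i+1})\neq0$. The matrix $(f_i(u_{j+1}))_{1\leq i,j\leq4}$ is then triangular and invertible. This contradicts $\dim W\leq3$.\eop

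\section{Proof of the theorem}

\subsection{Outline}

Let $V$ be a module over $\M(\Sigma)$. Put $n_\gamma=T_\gamma-1$, and $n_c=n_{\gamma_1}\cdots n_{\gamma_j}$ for a system $c=(\gamma_1,\dots,\gamma_j)$. We say that $V$ has {\em degree at most $d$} if $n_cV=0$ for one, and hence for every, $(d+1)$-system $c$. This property passes to submodules and quotients.

A {\em symbol of order $j$} in $V$ is an equivariant map $\sigma$ from the $j$-systems of $\Sigma$ to $V$ which is additive in each entry:
\[ \sigma(\dots,a\#b,\dots)=\sigma(\dots,a,\dots)+\sigma(\dots,b,\dots) \]
whenever $a$ and $b$ cross once and miss the other entries. A symbol of order $0$ is an invariant vector. For example, $[\gamma_1]\otimes\cdots\otimes[\gamma_j]$ is a symbol in $H^{\otimes j}$.

The theorem rests on three propositions.

\begin{proposition}\label{pdeg}
Let $g\geq4$. A projective representation of $\M(\Sigma)$ of dimension less than $2^g$ lifts to a linear representation, which has degree at most $\lceil g/2\rceil-1$.
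\end{proposition}

\begin{proposition}\label{psym}
A non-zero module of degree at most $d$, with $d\leq g-2$, contains a non-zero symbol of order at most $d$.
\end{proposition}

\begin{proposition}\label{phom}
Let $\sigma$ be a non-zero symbol in $V$ whose order $j$ is as small as possible. If $j\leq g-4$, the values of $\sigma$ are fixed by $\I(\Sigma)$.
\end{proposition}

Let us deduce Theorem \ref{main}, first for $\M=\M(\Sigma)$. Proposition \ref{pdeg} gives a lift $V$, which is unique because $\M$ is perfect. It has degree at most $d=\lceil g/2\rceil-1$, and $d\leq g-4$ since $g\geq6$. By Propositions \ref{psym} and \ref{phom}, each composition factor contains a non-zero vector fixed by $\I(\Sigma)$. This subgroup is normal, so it acts trivially on each factor, and hence unipotently on $V$.

Next let $\gamma$ be non-separating, and let $W\neq0$ be the generalized eigenspace of $T_\gamma$ for an eigenvalue $\lambda$. It is a module over $\M(\Sigma_\gamma)$. Choose a system $c$ in $\Sigma_\gamma$, as long as possible, with $n_cW\neq0$. It has at most $d$ entries. Every non-separating twist of $\Sigma_{(\gamma,c)}$ acts trivially on $n_cW$. By (M1) so does the whole group $\M(\Sigma_{(\gamma,c)})$, whose image contains $T_\gamma$. Thus $\lambda=1$.

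A composition factor is now an irreducible representation of $Sp(2g,\Z)$ in which transvections are unipotent. In characteristic zero we may assume $k=\C$. By superrigidity \cite{BMS,Ma}, the representation coincides with a rational one on a subgroup of finite index. Unipotent matrices have unique unipotent roots, so the two coincide on all transvections, and hence everywhere.

In characteristic $p$, transvections have order dividing some power $q$ of $p$. Their $q$-th powers normally generate the congruence subgroup of level $q$ \cite{Me}. The kernel of $Sp(2g,\Z/q)\to Sp(2g,\mathbb{F}_p)$ is a normal $p$-group, so it acts trivially. Finally, every irreducible representation of $Sp(2g,\mathbb{F}_p)$ over $k$ is the restriction of a rational one \cite{St}.

For $\M_g$, pull $\rho$ back to $\M(\Sigma)$ and lift it. The kernel of $\M(\Sigma)\to\M_g$ lies in $\I(\Sigma)$. It acts by unipotent scalars, that is trivially, so the lift descends to $\M_g$.\eop

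\subsection{Proof of proposition \ref{pdeg}}

Let $\rho:\M(\Sigma)\to PGL(V)$ with $\dim V<2^g$. We begin by choosing lifts of the twists.

Fix a non-separating curve $a$ and a lift $A\in GL(V)$ of $\rho(T_a)$. The commutator with $A$ defines a character of $\Stab(a)$, which is trivial because this group is perfect. Let $b$ cross $a$ once. We can scale a lift $B$ of $\rho(T_b)$ so that $ABA=BAB$. Then $(AB)^3$ commutes with $A$, and it lifts a mapping class which reverses $a$. So $A$ commutes with the lifts of all mapping classes which preserve the unoriented curve $a$.

Conjugating $A$, we obtain lifts of all non-separating twists, still denoted $T_\gamma$, such that
\[ \rho(f)\,T_\gamma\,\rho(f)^{-1}=T_{f(\gamma)}\qquad\mbox{for all } f\in\M(\Sigma). \]
This formula implies the commutation and braid relations. The lantern relation of (M4) has four twists on one side and three on the other. After multiplying all the lifts by one constant, we may assume that it holds too. We define $n_\gamma$ and $n_c$ using these lifts.

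\begin{lemma}\label{trivial}
Let $R$ be the complement of some disjoint handles in $\Sigma$, of genus at least $3$. Let $W\subset V$ be invariant under the $T_\gamma^{\pm1}$ with $\gamma$ non-separating in $R$. If $T_a=T_b$ on $W$ for two curves of $R$ which cross once, then all these $T_\gamma$ act trivially on $W$.
\end{lemma}
\pf By conjugation the equality holds for every such pair. So all the $T_\gamma$ restrict to one operator $T$ on $W$, and a lantern in $R$ gives $T^4=T^3$.\eop

Put $p=\lfloor g/2\rfloor$ and $q=\lceil g/2\rceil$. Choose disjoint subsurfaces $S_1,\dots,S_p$ of genus 2, each with one boundary circle. Each contains a chain of five non-separating curves, and we obtain an action of $(B_6)^p$ on $V$. Let $a_i,b_i$ be the first two curves of the $i$-th chain, and let $h_i\subset S_i$ be the handle which they span. If $g$ is odd, let $h_q$ be a further handle which misses all the $S_i$, with curves $a_q,b_q$ crossing once. Set $D_i=T_{a_i}-T_{b_i}$.

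\begin{lemma}\label{tensor}
$D_1\cdots D_q=0$.
\end{lemma}
\pf Let $J_i$ be the ideal $J$ in the $i$-th factor. Call a $(B_6)^p$-module $X$ {\em full} if $J_iX=X$ for all $i$. Quotients of full modules are full. A simple full module is a tensor product of $p$ simple modules, none of them killed by $J$. By Lemma \ref{braid}, a non-zero full module therefore has dimension at least $4^p$.

The module $M=J_1\cdots J_pV$ is full, because $J^2=J$, and it contains $D_1\cdots D_pV$. If $g$ is even, then $\dim V<4^p$ and so $M=0$.

If $g$ is odd, $T_{a_q}$ and $T_{b_q}$ are endomorphisms of $M$. Assume $M\ne0$ and let $\mu$ be an eigenvalue of $T_{a_q}$ on $M$. The image and the cokernel of $T_{a_q}-\mu$ are both quotients of $M$, so they are full, and the cokernel is non-zero. As $\dim M<2\cdot4^p$, the image is zero. Hence $T_{a_q}$ and its conjugate $T_{b_q}$ both act on $M$ as $\mu$, and $D_qM=0$.\eop

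We now replace the factors $D_i$ by $n_{a_i}$, one at a time. Suppose that $D_iY=0$, where
\[ Y=n_{a_1}\cdots n_{a_{i-1}}D_{i+1}\cdots D_q . \]
The complement $R$ of the handles $h_l$ with $l\neq i$ has genus $g-q+1\geq3$, and its twists commute with $Y$. Lemma \ref{trivial}, applied to $W=YV$, gives $n_{a_i}Y=0$. After $q$ steps we find that $n_c=0$ for $q$-systems $c$.

It remains to see that the lifts define a representation. Choose a system $c$, as long as possible, with $n_c\neq0$. It has fewer than $q$ entries, so we may take it disjoint from the subsurface of genus 3 in (M4). Each of the two further relators of (M4) evaluates on the lifts to a scalar. It is a word in non-separating twists of $\Sigma_c$, and these act trivially on $n_cV\neq0$. So both scalars are equal to 1. The lifts of the generators thus define a linear representation. By the conjugation formula it sends every non-separating twist to its chosen lift.\eop

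\subsection{Proof of proposition \ref{psym}}

We first describe symbols in terms of a single vector. Let $h_1,\dots,h_j$ be disjoint handles, with curves $a_i,b_i\subset h_i$ crossing once, and let $c_0=(a_1,\dots,a_j)$.

\begin{lemma}\label{criterion}
A vector $v$ is the value at $c_0$ of a symbol if and only if it is fixed by $\Stab(c_0)$ and $n_{a_i}n_{b_i}v=-v$ for all $i$.
\end{lemma}
\pf The first condition says that $\sigma(fc_0)=fv$ is well defined. Orient $b_i$ so that $T_{b_i}(a_i)=a_i\#b_i$. Then $T_{a_i}T_{b_i}(a_i)=b_i$. Additivity for this pair reads $T_{b_i}v=v+T_{a_i}T_{b_i}v$. Since $n_{a_i}v=0$, this is the equation $n_{a_i}n_{b_i}v=-v$. Up to exchanging the two crossing curves, every instance of additivity in the $i$-th entry is the image of this one by a mapping class.\eop

Let $V\neq0$ have degree at most $d$. Lowering $d$, we may assume that $n_{c_0}V\neq0$ for a $d$-system $c_0=(a_1,\dots,a_d)$ as above. For every $d$-system $c$, the non-separating twists of $\Sigma_c$ act trivially on $n_cV$. By (M1) the whole group $\Stab(c)$ does, and it contains the twists along the curves of $c$.

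Put $x_i=n_{a_i}$, $y_i=n_{b_i}$ and $M_i=\big(\prod_{l\neq i}x_l\big)V$. By what was just said, $x_i^2=y_i^2=0$ on $M_i$. On $M_i$ the braid relation therefore becomes
\begin{equation}\label{eqbraid}
x_i+x_iy_ix_i=y_i+y_ix_iy_i .
\end{equation}
Set $p_i=x_iy_ix_i$. Multiplying (\ref{eqbraid}) on the left by $x_iy_i$ gives
\begin{equation}\label{eqproj}
x_iy_i\,p_i=-p_i\quad\mbox{on } M_i .
\end{equation}

We claim that $p_1\cdots p_i\,x_{i+1}\cdots x_dV\neq0$ for all $i$. This holds for $i=0$. Suppose that it holds for $i-1$, and put
\[ W=p_1\cdots p_{i-1}\,x_{i+1}\cdots x_dV\subset M_i . \]
This is a module over $\M(R)$, where $R$ is the complement of the handles $h_l$ with $l\neq i$, and $x_iW\neq0$. If $p_iW=0$, then by conjugation $y_ix_iy_iW=0$, and (\ref{eqbraid}) gives $T_{a_i}=T_{b_i}$ on $W$. Then $\M(R)$ acts on $W$ through a cyclic group. It is perfect, as $R$ has genus $g-d+1\geq3$, so it acts trivially. This contradicts $x_iW\neq0$ and proves the claim.

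Take $v\neq0$ in $p_1\cdots p_dV$. It lies in $n_{c_0}V$, so it is fixed by $\Stab(c_0)$. It lies in each $p_iM_i$, so $x_iy_iv=-v$ by (\ref{eqproj}). Lemma \ref{criterion} finishes the proof.\eop

\subsection{Proof of proposition \ref{phom}}

All symbols of order less than $j$ in $V$ vanish, and $j\leq g-4$. The case $j=0$ is clear, so let $j\geq1$. We vary successively one, two and three entries of $\sigma$. Permuting the entries of a symbol gives a symbol, so each statement below holds for any choice of positions.

\begin{lemma}\label{one}
For every $(j-1)$-system $c'$ there is a homomorphism $c'^\perp\to V$ which sends $[\gamma]$ to $\sigma(\gamma,c')$ whenever $(\gamma,c')$ is a system.
\end{lemma}
\pf Lemma \ref{linear} gives a homomorphism $\ell_{c'}:H_1(U\Sigma_{c'})\to V$. For an entry $\gamma_i$ of $c'$, let $\kappa_i$ be the sum of the lifts of the two boundary circles created by cutting along $\gamma_i$, taken with the boundary orientation. The kernel of $H_1(U\Sigma_{c'})\to c'^\perp$ is generated by $\zeta$ and the $\kappa_i$. It suffices to show that the equivariant maps $c'\mapsto\ell_{c'}(\zeta)$ and $c'\mapsto\ell_{c'}(\kappa_i)$ are symbols, for then they vanish.

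Let $a$ and $b$ cross once and span a handle $h$. Consider three systems $c'$ whose $l$-th entries are $a$, $b$ and $a\#b$, and whose other entries agree and miss $h$. Let $Q$ be obtained from $\Sigma$ by removing $h$ and cutting along these other entries. It lies in each of the three cut surfaces.

Each of the classes $\zeta$ and $\kappa_i$ comes from an element $\xi\in H_1(UQ)$ which is the same for the three systems. This is clear for $\zeta$ and for $\kappa_i$ with $i\neq l$. For $i=l$ we have $\kappa_l=\zeta-\overrightarrow{\partial h}$, because $h$ cut along any of the three curves is a pair of pants. Write $\xi=\sum m_\alpha\vec\alpha$ with the $\alpha$ non-separating in $Q$. Then
\[ \ell_{c'}(\xi)=\sum m_\alpha\,\sigma(\alpha,c'), \]
and the right hand side is additive in the $l$-th entry of $c'$.\eop

\begin{lemma}\label{two}
If $j\geq2$ and $c''$ is a fixed $(j-2)$-system, then $\sigma(\alpha,\beta,c'')$ depends only on the classes $[\alpha],[\beta]\in H$.
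\end{lemma}
\pf We omit $c''$ from the notation. Let $R=\Sigma_{c''}$ and $Y=c''^\perp$. Let $Y_0\subset Y$ be generated by the classes of the boundary circles of $R$, so that $H_1(\widehat R)=Y/Y_0$. Lemma \ref{one} gives homomorphisms
\[ \varphi_\beta:Y\cap\beta^\perp\to V,\qquad \psi_\alpha:Y\cap\alpha^\perp\to V, \]
with $\varphi_\beta([\alpha])=\sigma(\alpha,\beta)=\psi_\alpha([\beta])$. We must show that $\varphi_\beta$ depends only on $[\beta]$.

For $s\in Y_0$, the map $\alpha\mapsto\psi_\alpha(s)$ is $\M(R)$-equivariant. It is additive, because $s$ is an integer combination of non-separating curves in the complement of any given handle of $R$. By Lemma \ref{linear} it defines a homomorphism $\chi_s:H_1(UR)\to V$, which depends additively on $s$.

Let $\beta,\beta'$ be adjacent in $R$, and put $s=[\beta']-[\beta]\in Y_0$. If $\alpha$ is non-separating in one of the two pieces which they bound, then $(\alpha,\beta)$ and $(\alpha,\beta')$ are systems. Hence
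\begin{equation}\label{eqadj}
\varphi_{\beta'}([\alpha])-\varphi_\beta([\alpha])=\psi_\alpha(s)=\chi_s(\vec\alpha).
\end{equation}

Apply this first to a slide across a boundary circle $e$, so that $s=\pm[e]$. The larger piece $B$ has genus at least 2. So (\ref{eqadj}) extends by linearity to all of $H_1(UB)$, and its left hand side factors through $H$. The image of $H_1(UB)$ in $H_1(UR)$ contains $\zeta$ and the lifts of all boundary circles of $R$. For $e$ this follows from the pair of pants relation. That image therefore contains the kernel of $H_1(UR)\to Y$, and $\chi_{[e]}$ vanishes on this kernel. Consequently every $\chi_s$ is a homomorphism defined on $Y$.

For any adjacent pair, the classes of the curves $\alpha$ allowed in (\ref{eqadj}) generate $Y\cap\beta^\perp=Y\cap\beta'^\perp$. So on this group
\[ \varphi_{\beta'}-\varphi_\beta=\chi_{[\beta']-[\beta]} . \]
If $[\beta]=[\beta']$ in $H$, join the two curves by a sequence of adjacent ones and add up these equalities. The sum is $\varphi_{\beta'}-\varphi_\beta=\chi_0=0$.\eop

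With three entries a symbol can fail to be homological. The next lemma shows that the failure is as invariant as possible.

\begin{lemma}\label{three}
Let $j\geq3$, and let $\Sigma'\subset\Sigma$ have one boundary circle and genus $m\geq7$. Let $c=(\gamma_1,\gamma_2,\gamma_3,c'')$ be a $j$-system whose first three entries lie in $\Sigma'$ and whose other entries miss $\Sigma'$. For every $\tau\in\I(\Sigma')$, the vector $\sigma(\tau c)-\sigma(c)$ is fixed by $\M(\Sigma')$.
\end{lemma}
\pf We work inside $\Sigma'$, take stabilizers in $\M(\Sigma')$, and omit $c''$. Let $\gamma$ be a non-separating curve and let $X=[\gamma]^\perp\subset H_1(\Sigma')$. Call a pair $(x,y)$ in $X$ a {\em frame} if $x,y,[\gamma]$ is a basis of an isotropic direct summand. A frame is represented by curves $\alpha,\beta$ such that $(\alpha,\beta,\gamma)$ is a system. By Lemma \ref{two} we may put
\[ F_\gamma(x,y)=\sigma(\alpha,\beta,\gamma). \]
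By Lemma \ref{one}, $F_\gamma(\cdot,y)$ extends to a homomorphism on $X\cap y^\perp$, and likewise in the second variable.

Let $\gamma'$ be disjoint from $\gamma$ and homologous to it. The two curves cut $\Sigma'$ into a piece $A$ and a piece $B$, where $B$ contains $\partial\Sigma'$. We call the genus of $A$ the {\em width} of the pair. There is an orthogonal splitting $X=X_A\oplus X_B$. Here $X_B$ is the image of $H_1(B)$, and $X_A$ is the homology of a subsurface of $A$ of the same genus with one boundary circle. Write $x=x_A+x_B$, and put
\[ \omega_A(x,y)=x_A\cdot y_A,\qquad \Delta_{\gamma,\gamma'}=F_{\gamma'}-F_\gamma . \]
The form $\omega_A$ depends only on $A$. By Lemma \ref{one}, applied to the third entry, $\Delta=\Delta_{\gamma,\gamma'}$ vanishes on frames represented by curves that miss both $\gamma$ and $\gamma'$.

\medskip
\noindent{\em Step 1. If $A$ has genus at least $2$ and $B$ has genus at least $3$, then $\Delta=\omega_A\cdot z(\gamma,\gamma')$ for some vector $z(\gamma,\gamma')\in V$.}

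Call $y\in X$ {\em good} if $y_B$ is primitive modulo $[\gamma]$. A good element $y$ of $X_B$ is the class of a non-separating curve $\beta$ of $B$. The group $X\cap y^\perp$ is then generated by non-separating curves of $A$ and of $B_\beta$. The same argument applies in the other variable, so
\begin{equation}\label{eqB}
\Delta(\cdot,y)=0\quad\mbox{and}\quad\Delta(y,\cdot)=0\qquad\mbox{for good } y\in X_B .
\end{equation}
Notice that (\ref{eqB}) also holds when $A$ has genus one.

Now let $y$ be any good element. The projection $X\cap y^\perp\to X_A$ is onto. Its kernel is generated by good elements $x\in X_B$ for which $(x,y)$ is a frame, and $\Delta(x,y)=0$ for these by (\ref{eqB}). Thus $\Delta(x,y)=\lambda_y(x_A)$ for a homomorphism $\lambda_y:X_A\to V$. In the same way $\Delta(x,y)=\mu_x(y_A)$ when $x$ is good.

We show that $\lambda_y$ depends only on $y_A$. Let $y,y'$ be good with $y_A=y'_A$, and suppose first that $(y_B,y'_B)$ is a frame. Choose a symplectic family $e_1,f_1,e_2,f_2,e_3,f_3$ in $X_B$ with $e_1=y_B$ and $e_2=y'_B$. Given $u\in X_A$, put
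\[ x=u+n(f_1+f_2)+e_3, \]
where the integer $n$ is chosen so that $x\cdot y=x\cdot y'=0$. Then $x$ is good and $(x,y)$, $(x,y')$ are frames. Hence $\lambda_y(u)=\mu_x(y_A)=\lambda_{y'}(u)$. In general, since $B$ has genus at least 3, some $e\in X_B$ forms a frame with each of $y_B$ and $y'_B$, and we compare both $y$ and $y'$ with $y_A+e$.

Similarly $\mu_x$ depends only on $x_A$. It follows that there is a bilinear map $\nu:X_A\times X_A\to V$ with $\Delta(x,y)=\nu(x_A,y_A)$ for all frames in which $y$ is good. For an arbitrary frame, choose a symplectic pair $e,f$ in $X_B$ orthogonal to $x_B$ and $y_B$. Then $y+e$ and $e$ are good, and
\[ \Delta(x,y)=\Delta(x,y+e)-\Delta(x,e)=\nu(x_A,y_A). \]

Finally, $\nu$ vanishes on frames contained in $X_A$, since these are represented in $A$. As $A$ has genus at least 2, $\nu(u,\cdot)$ vanishes on $u^\perp$ for each primitive $u\in X_A$. Apply this to the vectors of a symplectic basis and to sums of two of them. It follows that $\nu$ is the intersection form multiplied by a fixed vector, which proves Step 1.

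\medskip
\noindent{\em Step 2. The same formula holds for pairs of width one.}

Let $(\gamma,\gamma')$ have width one. Choose $\gamma''\subset B$ such that $\gamma'$ and $\gamma''$ bound a piece $A'\subset B$ of genus 2. The remaining piece has genus $m-4\geq3$, so Step 1 applies to $(\gamma,\gamma'')$ and $(\gamma',\gamma'')$. It gives
\[ \Delta_{\gamma,\gamma'}=(\omega_A+\omega_{A'})\,z(\gamma,\gamma'')-\omega_{A'}\,z(\gamma',\gamma''). \]
Evaluate on a frame in $X_B$ with $\omega_{A'}=1$. The left hand side and $\omega_A$ vanish there, the former by (\ref{eqB}). So the two vectors on the right are equal, and $\Delta_{\gamma,\gamma'}=\omega_A\cdot z(\gamma,\gamma')$, where $z(\gamma,\gamma')$ is their common value.

In Steps 1 and 2 the vector $z(\gamma,\gamma')$ is determined by the pair, since $\omega_A$ takes the value 1 on some frame. It therefore depends equivariantly on the pair.

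\medskip
\noindent{\em Step 3. Independence of the pair.}

Say that $\gamma'$ is a {\em successor} of $\gamma$ if the pair has width one and $A$ lies on the left of $\gamma$. Let $\gamma'$ be a successor of $\gamma$. Choose a successor $\gamma''$ of $\gamma'$ inside $B$, and let $A'$ be the piece between them. Evaluate $\Delta_{\gamma,\gamma''}=\Delta_{\gamma,\gamma'}+\Delta_{\gamma',\gamma''}$ on frames where $(\omega_A,\omega_{A'})$ equals $(1,0)$ and $(0,1)$. We obtain
\begin{equation}\label{eqz}
z(\gamma,\gamma')=z(\gamma,\gamma'')=z(\gamma',\gamma'').
\end{equation}
This vector is fixed by $\M(B)$, which preserves $(\gamma,\gamma')$, and by $\M(A\cup A')$, which preserves $(\gamma,\gamma'')$. By (M3), applied to $\Sigma'_\gamma$ with $P=A$ and $P'=A\cup A'$, it is fixed by $\Stab(\gamma)$.

The group $\Stab(\gamma)$ is transitive on the successors of $\gamma$. So $z(\gamma):=z(\gamma,\gamma')$ does not depend on the successor $\gamma'$. By (\ref{eqz}) we have $z(\gamma)=z(\gamma')$.

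\medskip
We can now finish the proof of the lemma. The curves $\gamma_3$ and $\tau\gamma_3$ are joined by a sequence of adjacent curves of $\Sigma'$. Subdividing each piece $A$, we may assume that of any two consecutive curves one is a successor of the other. The vector $z$ is constant along this sequence. With $x=[\gamma_1]$ and $y=[\gamma_2]$ we find that
\[ \sigma(\tau c)-\sigma(c)=F_{\tau\gamma_3}(x,y)-F_{\gamma_3}(x,y) \]
is an integer multiple of $z(\gamma_3)$. It is therefore fixed by $\Stab(\gamma_3)$. Exchanging the roles of the first and third entries, we see that it is also fixed by $\Stab(\gamma_1)$. By (M2) it is fixed by $\M(\Sigma')$.\eop

We now prove the proposition. Take disjoint handles $h_1,\dots,h_g$ with curves $a_i,b_i$ as before. Let $c_0=(a_1,\dots,a_j)$ and $v=\sigma(c_0)$. Since $\I(\Sigma)$ is normal, it suffices to show that it fixes $v$.

Suppose that it does not. By (M6) there is a subsurface $S$, which contains three of the handles and misses the others, and an element $\tau\in\I(S)$ such that
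\[ w=\tau v-v\neq0 . \]
If $S$ contained at most two of the handles $h_1,\dots,h_j$, then $\tau c_0$ would differ from $c_0$ in at most two entries, with the same homology classes. Lemmas \ref{one} and \ref{two} would give $w=0$. So $j\geq3$, and after renumbering $S$ contains $h_1,h_2,h_3$. Put $c''=(a_4,\dots,a_j)$.

Enlarge $S$ to a subsurface $\Sigma'$ with one boundary circle, of genus $g-j+3\geq7$, which misses $h_4,\dots,h_j$. By Lemma \ref{three}, $w$ is fixed by $\M(\Sigma')$. It is also fixed by $\M(\Sigma_{c''}\setminus S)$, because this group commutes with $\tau$ and fixes $c_0$. By (M3), applied to $\Sigma_{c''}$ with $P=S$ and $P'=\Sigma'$, the vector $w$ is fixed by $\Stab(c'')$.

For $4\leq i\leq j$ the element $\tau$ commutes with $T_{a_i}$ and $T_{b_i}$, so $n_{a_i}n_{b_i}w=-w$. By Lemma \ref{criterion}, $w$ is the value of a non-zero symbol of order $j-3$. This contradicts the choice of $j$, and proves Proposition \ref{phom} and with it Theorem \ref{main}.\eop

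\end{document}
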